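\documentclass[10pt]{article}
\usepackage[hmargin=28mm,vmargin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\TI}{T^2\times I}
\DeclareMathOperator{\sd}{sd}

\title{A polynomial bound on Pachner moves\\ for each Haken 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Algorithms in 3-manifold topology rely on normal surfaces, which can be
exponentially large. For this reason the known bounds on the number of
Pachner moves between two triangulations are exponential or worse.
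We prove that for each Haken 3-manifold there is a polynomial bound.
This covers the exterior of every knot and every non-split link.
The main tool is a procedure that turns an exponentially large normal
surface into a subcomplex using only polynomially many moves.
\end{abstract}

\section{Introduction}

Most algorithms for knots and 3-manifolds take a triangulation and search
it for a normal surface. Much work has gone into making this search fast,
and the tree traversal algorithm of Burton and Ozlen \cite{BO} is a leading
example. The surfaces themselves, however, remain large: with $n$
tetrahedra, the coordinates of a vertex normal surface can be exponential
in $n$.

In practice one first tries something more elementary, which is to simplify
the triangulation by Pachner moves \cite{Pachner}. This is remarkably
effective \cite{Burton}, although hard instances exist \cite{HL}, and a
closely related problem of finding shortest sequences of moves is NP-hard
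\cite{TT}. Theory has lagged far behind experiment. For the 3-sphere the
best published bounds are of the form $2^{O(n^2)}$, due to Mijatovi\'c
\cite{M1} and King \cite{King}. For knot exteriors and for fibre-free Haken
manifolds, Mijatovi\'c \cite{M2,M3} gives towers of exponentials, which are
uniform in the manifold. These arguments make normal surfaces simplicial
one disc at a time, so they cannot give a subexponential bound even when
the manifold is fixed.

In this paper a \emph{Haken manifold} is a compact, connected, orientable,
irreducible 3-manifold with incompressible (possibly empty) boundary that
contains a two-sided incompressible surface other than a disc or a sphere.

\begin{theorem}\label{t-main}
Let $M$ be a Haken manifold, the solid torus or the 3-sphere. There is a
polynomial $p_M$ such that any two triangulations of $M$ with at most $n$
tetrahedra are related by at most $p_M(n)$ Pachner moves.
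\end{theorem}

There are no further hypotheses. The manifold may be toroidal, Seifert
fibred or a surface bundle, and its boundary may have any genus. The degree
of $p_M$ depends on $M$.

\begin{corollary}
The exterior of every knot, and of every non-split link, admits a
polynomial bound on Pachner moves. For each $M$ in Theorem~\ref{t-main},
a sequence of Pachner moves is a polynomial-size certificate that a given
triangulation represents $M$.
\end{corollary}

The proof must overcome three obstacles.
\begin{itemize}
\item \emph{Normal surfaces are exponentially large.}
In Section~\ref{s-str} we make a normal surface simplicial by working on
whole stacks of parallel pieces at once. A spanning tree reduces the
problem to one dimension, where a Euclidean algorithm applies.
\item \emph{The Euclidean algorithm can be slow.}
A long spiral in the surface would need exponentially many moves. We show
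that a long spiral forces many copies of a normal summand, and we choose
surfaces that have no such summands.
\item \emph{Hierarchies are not rigid.}
Cutting along a surface creates $I$-bundles and Seifert pieces, in which
there are infinitely many ways to continue. Section~\ref{s-haken} reduces
these to finitely many, at polynomial cost.
\end{itemize}
Section~\ref{s-balls} deals with the balls that remain at the end of a
hierarchy.

The closest earlier result is Lackenby's polynomial bound on Reidemeister
moves for each link type \cite{L1,L2}. His proof uses arc presentations,
which are not available for a general triangulation. From it we take two
principles: parallel parts of a surface should be simplified together, and
the obstruction to doing so should be a normal summand. Our treatment of
intervals owes much to Agol, Hass and Thurston \cite{AHT} and to Rauzy
\cite{Rauzy}. Lemma~\ref{l-forest} is a discrete form of Gaboriau's theorem
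on independent generators \cite{Gab}, and Proposition~\ref{p-coil}
resembles the bound of Robson and Diekert for quadratic word equations
\cite{RD}. The use of hierarchies follows Haken, Matveev \cite{Mat} and
Mijatovi\'c.

\section{Preliminaries}\label{s-prelim}

Throughout, $M$ is one of the manifolds in Theorem~\ref{t-main}. In
particular it contains no projective plane. We work in the PL category.

\subsection{Triangulations and cellulations}

Triangulations are generalised triangulations, as in \cite{BO}, and are
considered up to isomorphism. The \emph{interior moves} are the 1--4 and
2--3 moves and their inverses. A \emph{boundary move} attaches a
tetrahedron along one, two or three boundary triangles, or removes one in
the reverse manner. Both kinds are Pachner moves. Boundary moves are used
only in Section~\ref{s-proof}.

\begin{lemma}\label{l-cone}
Let $B$ be a shellable triangulated ball, mapped simplicially into a
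triangulation and injectively on its interior. Then $|B|$ interior moves
replace $B$ by the cone on $\partial B$.
\end{lemma}
\begin{proof}
Perform a 1--4 move on the first tetrahedron. Each later tetrahedron meets
the current cone in one, two or three faces, and is absorbed by a 2--3,
3--2 or 4--1 move.
\end{proof}

Together with the relative form of Alexander's theorem
\cite[Theorem 3.2.B]{TV}, this gives the \emph{relative Pachner theorem}:
two simplicial triangulations of a compact 3-manifold that agree on the
boundary are related by interior moves. We use it only for triangulations
of bounded size.

A \emph{cellulation} $\C$ of $M$ is obtained from finitely many balls, whose
boundaries are divided into polygons, by identifying polygons in pairs
(compare \cite{Kir}). Closed cells need not be embedded. All our
cellulations induce the same simplicial triangulation of $\partial M$, and
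the barycentric subdivision $\sd\C$ is taken relative to $\partial M$. The
\emph{size} of $\C$ is the number of tetrahedra in $\sd\C$. A change of
cellulation is \emph{cheap} if the two barycentric subdivisions are related
by a number of interior moves polynomial in the two sizes. To \emph{split}
a 3-cell is to cut it along a properly embedded disc, and the reverse
operation is to \emph{merge}.

\begin{lemma}\label{l-cheap}
A triangulation $\T$ is $O(|\T|)$ interior moves from $\sd\T$. Moreover the
following changes are cheap:
\begin{enumerate}[(a)]
\item splitting or merging;
\item changing the cell structure on the 2-skeleton, keeping the same
3-cells;
\item for closed $M$, passing between two cellulations when the 2-skeleton
of one is triangulated and collapses simplicially onto that of the other.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that a triangulation subdivides $\C$ and is shellable on each
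3-cell. Apply Lemma~\ref{l-cone} to each 3-cell. Next apply it around each
interior 2-cell, where we see the suspension of a triangulated disc. Then
apply it around each interior 1-cell, where we see the join of a path and a
circle. These balls are shellable, and the result is $\sd\C$. This proves
the first statement. A cone on a 2-sphere is shellable, and so is the union
of two such cones along a disc. This proves (a), and also (b) when one
structure subdivides the other.

For (b) in general, let $\Sigma$ be the union of $\partial M$ and the points
where the 2-skeleton is not a surface. We may assume that the two
structures agree on $\Sigma$. Call the components of the rest of the
2-skeleton \emph{strata}. Each stratum $F$ lifts to the boundary sphere of a
3-cell, and $M$ contains no projective plane, so $F$ is two-sided and
planar. Delete edges until $F$ is a single 2-cell. Sliding the end of an
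edge along an adjacent edge amounts to an addition followed by a deletion.
Quadratically many slides reduce the edges in $F$ to arcs that run, in a
prescribed order, from a fixed vertex on one boundary component to fixed
vertices on the others. Two such systems differ by a homeomorphism of $F$
that fixes $\partial F$, and this extends over the 3-cells by coning.

For (c), let $Q\subset M$ be a simplicial complex whose regular
neighbourhood has a complement consisting of balls. Let $\Hd(Q)$ be the
cellulation whose 3-cells are these balls and the handles of the
neighbourhood, one for each simplex of $Q$. An elementary collapse of $Q$
merges two handles, in turn, into a complementary ball. It therefore
suffices to prove:
\begin{equation}\label{e-handle}
\text{if $Q$ triangulates the 2-skeleton of $\C$, then passing from $\C$ to
$\Hd(Q)$ is cheap.}
\end{equation}
Cone off the 3-cells to get a triangulation $\mathcal K$. Its second
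barycentric subdivision is shellable on each tetrahedron, and on each
handle of the associated handle decomposition, so it arises from either by
splitting. Now merge the handles of the simplices not in $Q$ into the
handles of the cone points, in order of increasing dimension. Each is
attached along a disc, and the result is $\Hd(Q)$.
\end{proof}

By (b) we may specify a cellulation by its 3-cells alone. Since strata are
planar, the size can be taken linear in the number of incidences between
edges of $\Sigma$ and local sheets of the 2-skeleton.

Let $F$ be a two-sided surface that is a subcomplex. After a barycentric
subdivision, a collar of $F$ is cut off by splitting each adjacent
tetrahedron once. We call this \emph{shaving}. The collar is the product of
a cell structure on $F$ with an interval. By splitting and merging we can
divide it into layers, and add or delete an edge of the cell structure in
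any layer. Suppose that a graph on $F$ is $\ell$ such \emph{elementary
changes} away from the triangulation of $F$. Making the changes in
successive layers, and then undoing them, makes that graph simplicial on a
parallel copy of $F$. The cost is polynomial in $\ell$ and the size.

\subsection{Boundary patterns and normal surfaces}

We follow \cite{Mat,L2}. Let $X$ be a compact orientable 3-manifold. A
\emph{pattern} $P\subset\partial X$ is a union of circles and trivalent
graphs. Its \emph{faces} are the components of $\partial X-P$. A subset is
\emph{clean} if it misses $P$. An annulus in $\partial X$ is \emph{almost
clean} if it meets $P$ only in core circles. The pair $(X,P)$ is
\emph{admissible} if $X$ is irreducible and every face is incompressible.

A connected two-sided surface is \emph{essential} if it is incompressible,
has no clean boundary-compression disc, and is none of the following: a
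sphere, a boundary-parallel disc meeting $P$ in zero or two points, a
boundary-parallel torus, or a clean annulus parallel to an almost clean
annulus. Cutting along an essential surface preserves admissibility. An
admissible pair is \emph{simple} if it has no essential torus and no
essential clean annulus. Two surfaces are \emph{strongly equivalent} if they
differ by a homeomorphism of $X$ whose restriction to $\partial X$ is
isotopic to the identity through maps preserving $P$. The \emph{weight} of a
normal surface is its number of intersections with the edges.

\begin{theorem}[Jaco--Oertel \cite{JO}; Matveev
{\cite[3.3.25, 4.1.36, 6.3.20, 6.3.21]{Mat}}; see {\cite[\S2]{L2}}]
\label{t-sum}
Let $(X,P)$ be admissible and triangulated, with $P$ simplicial. An
essential surface has a normal representative $S$ of least weight in its
strong equivalence class. Suppose that $S$ is a sum of two non-empty normal
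surfaces. Then each component of each summand is incompressible and has no
clean boundary-compression disc. No component is a sphere, a projective
plane, a clean disc, or a clean annulus parallel to an almost clean
annulus. No component is parallel to a torus $T\subset\partial X$ that is
clean or meets $S$ in at most one curve.
\end{theorem}

We also use three standard facts about an admissible pair; see
\cite[Chapter 6]{Mat} and \cite{Joh}.
\begin{itemize}
\item \emph{Kneser--Haken finiteness.} The number of disjoint essential
clean annuli and tori is bounded, provided that no two are parallel across
a product whose sides are almost clean.
\item \emph{JSJ decomposition.} There is a canonical system of essential
clean annuli and tori, which can be isotoped off any disjoint union of such
surfaces. It cuts $X$ into simple pieces, Seifert pieces with vertical
faces, and $I$-bundles whose horizontal boundary is a union of faces. All
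other essential clean annuli and tori can be isotoped into the Seifert and
$I$-bundle pieces.
\item \emph{Johannson finiteness.} If $(X,P)$ is simple and not Seifert
fibred, then its homeomorphisms induce only finitely many
pattern-preserving isotopy classes on $\partial X$.
\end{itemize}

\subsection{Mapping classes}

\begin{theorem}[Lackenby--Purcell \cite{LP1,LP2}]\label{t-lp}
\begin{enumerate}[(a)]
\item Let $F$ be a closed orientable surface of positive genus. If
$F\times I$ has a triangulation with $t$ tetrahedra and with one-vertex
triangulations at both ends, then the two ends are related by $O_F(t)$
flips.
\item If the lens space $L(p,q)$, with $0<q<p$, has a triangulation with
$t$ tetrahedra, then the continued fraction coefficients of $p/q$ sum to
$O(t)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Tao \cite{Tao}]\label{t-tao}
Fix an orientable surface of finite type and a word metric on its mapping
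class group. Conjugate elements $f,g$ have a conjugator of length
$O(|f|+|g|)$.
\end{theorem}

\section{Straightening a normal surface}\label{s-str}

In this section $\T$ is a triangulation of $M$ with $n$ tetrahedra. The
submanifold $X\subset\operatorname{int}M$ is a union of tetrahedra, $P$ is a
simplicial pattern on $\partial X$, and $S$ is a connected two-sided normal
surface in $X$. We allow two settings. Either $\T$ is the barycentric
subdivision of a simplicial triangulation, or else $X=M=S^3$ and $\T$ is
arbitrary. In the second setting $S$ may contain octagons, with at most one
type of quadrilateral or octagon in each tetrahedron.

\begin{defn}
The surface $S$ is \emph{$k$-lean} if no non-empty normal surface $R$
satisfies $kR\le S$ in every coordinate.
\end{defn}

A $k$-lean surface has weight at most $k\,2^{O(n)}$. Indeed, it is a
combination of $O(n)$ vertex surfaces with non-negative coefficients, and
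each coefficient is less than $k$. Vertex surfaces have coordinates
$2^{O(n)}$ by Cramer's rule and Hadamard's inequality, as in
\cite{HLP,BO}.

\begin{theorem}\label{t-str}
Suppose that $S$ is $k$-lean and that $|\chi(S)|$, $|\partial S|$ and
$|S\cap P|$ are at most $k$. Then $(n+k)^{O(1)}$ interior moves convert $\T$
into a triangulation in which the following are subcomplexes, for some
collar $\partial X\times[0,1]$ of $\partial X=\partial X\times\{0\}$ in $X$:
the simplices of $\T$ outside $X$, the surface $\partial X\times\{1\}$, the
walls $P\times[0,1]$, and the part of $S$ outside the collar.
\end{theorem}

Put $N=n+k$. For the rest of this section, \emph{polynomial} means bounded
by a universal polynomial in $N$.

\subsection{Reduction to a curve}

Remove a thin collar of $\partial S$ from $S$, and call the rest $S_0$. The
normal discs divide $S_0$ into polygons, and the vertices on $\partial S_0$
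are trivalent. The vertices, edges and faces of $S_0$ come in $O(n)$
linearly ordered \emph{stacks} of parallel cells. Consecutive cells in a
stack are \emph{neighbours}. For each side $\sigma$ of $S$, passing to the
neighbour on that side is a partial map, which we call \emph{translation}.
It preserves incidence and is injective on connected sets.

\begin{lemma}\label{l-forest}
There is a connected subgraph $G$ of the 1-skeleton of $S_0$ that contains
$\partial S_0$ and all the vertices, has first Betti number $|\partial S|$,
and meets the stacks of edges in $O(n)$ intervals.
\end{lemma}
\begin{proof}
Order the edges stack by stack, with the boundary edges first. Call an edge
\emph{redundant} if it forms a cycle with earlier edges. Let $G$ consist of
the boundary edges and the edges that are not redundant.

Suppose that $a$ is redundant and that the next edge $a'$ in its stack,
lying on side $\sigma$, is not. Let $E_\sigma$ be the graph of edges that
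have a neighbour on side $\sigma$. Then $a$ is not redundant within
$E_\sigma$, since otherwise translating its cycle would show that $a'$ is
redundant. The graph $E_\sigma$ omits $O(n)$ edges, so its first Betti
number is only $O(n)$ less than that of the whole 1-skeleton. Hence there
are $O(n)$ such edges $a$.
\end{proof}

Let $D$ be a regular neighbourhood of $G$ in $S$, let $D'$ be the closure of
$S_0-D$, and let $\Gamma=\partial D$. We call $D$ the \emph{inside} of
$\Gamma$ and $D'$ the \emph{outside}. The components of $\Gamma$ that lie in
the collar of $\partial S$ are \emph{outer}; they do not meet $D'$.

Each edge of $S_0$ gives a \emph{chord} with ends on $\Gamma$. An edge of
$G$ gives an arc across $D$, and any other edge gives its intersection with
$D'$. The chords cut $D$ and $D'$ into \emph{regions}, which correspond to
the vertices and the faces of $S_0$ respectively. Each region has $O(n)$
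sides. The ends of the chords are \emph{marks}, and they cut $\Gamma$ into
\emph{segments}. Each segment that is not outer corresponds to a corner of
a face of $S_0$.

Choose $O(k)$ \emph{special} chords that cut $D$ and $D'$ into discs and
have at least two ends on each component of $\Gamma$. Their ends are the
\emph{permanent} marks. On each side of $\Gamma$, the regions and the
remaining chords form a dual forest.

Divide the stacks of edges into $O(N)$ intervals, called \emph{bands}, so
that each band lies in $G$ or misses $G$, and each special edge is a band by
itself. The ends of the chords of a band form two \emph{columns} of marks,
each identified with the band. A \emph{block} is a maximal interval of
faces in a stack whose corresponding edges lie in the same bands. A
\emph{letter} is the family of segments at a given corner of a given block.
For outer segments, it is the family at a given junction of two blocks.
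There are $O(N)$ blocks and letters. Each letter joins an interval in a
column isometrically to another such interval. At each column the two
directions along $\Gamma$ are the two \emph{sides} of the column.

An arc of $\Gamma$ between marks reads a \emph{word} in the oriented
letters. The marks from which a given word can be read form an interval,
its \emph{domain}, and the word moves this interval by an isometry. Arcs
that read the same word are \emph{parallel}.

Let $A$ be a set of marks that contains the permanent ones. An
\emph{$A$-gap} is a component of $\Gamma-A$. Let $\|A\|$ be the number of
\emph{jumps} of $A$, meaning pairs of neighbours in a column of which
exactly one lies in $A$.

\begin{lemma}\label{l-gaps}
The $A$-gaps fall into $O(N+\|A\|)$ families of consecutive parallel arcs.
\end{lemma}
\begin{proof}
Start from two neighbouring marks of $A$ and follow them together along
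$\Gamma$. Either they return to $A$ together along parallel arcs, or they
first reach a jump or the end of a letter. The process is reversible, so
each of these obstacles stops $O(1)$ pairs.
\end{proof}

\subsection{Spirals are short}

Fix $t\ge1$. Consider a cyclic word $c$, up to rotation and inversion, that
is not a proper power and acts on its domain as a translation by $\pm t$.
Its \emph{height} $h(c)$ is the largest size of the domain of a rotation of
$c$. Every rotation is a subword of the square of every other, so these
sizes differ by at most $t$. An arc that reads a rotation of $c$ is a
\emph{turn}.

\begin{prop}\label{p-coil}
There is a polynomial $K$, independent of $t$, such that $h(c)\le Kt$ for
every such word $c$.
\end{prop}
\begin{proof}
\emph{Step 1: there are few words to consider.}
Suppose $h(c)\ge10t$, and read $c^2$ from an end of its domain. The arc
passes through a segment that is extreme in its letter. A whole turn runs
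from an end $x$ of this segment to $x\pm t$. This turn is determined by $x$,
a direction and a sign. So there are at most $C_1N$ such words, for a
universal constant $C_1$. Put $H=2C_1kN+10$, and call $c$ a \emph{coil} if
$h(c)\ge Ht$. The letters of a coil avoid the permanent marks.

A mark is \emph{deep} for a coil $c$ if $\Gamma$ reads two turns of $c$ on
each side of it. A deep mark has a well-defined position in $c$, because
$c$ is not a proper power and a reduced word is not conjugate to its
inverse. The deep marks at a given position form an interval $I$, with
$h(c)-4t\le|I|\le h(c)$. For the same reason, the turn $\ell_x$ from
$x\in I$ to $x+t$ contains no mark of $I$ in its interior. These turns
therefore have disjoint interiors.

\emph{Step 2: tiles.}
Fix a side $s$ of $\Gamma$, which must be the inside if $c$ is outer. A walk
along $\Gamma$ gives a walk in the dual forest on side $s$, which crosses
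each edge at most once in each direction. Label each crossing by its band
and direction. No two edges leaving a vertex have the same label, so
backtracking can be read from the labels. A turn of $c$ spells a word in
the labels. This word is not freely trivial, since the turn starts and ends
in different regions. Let $a_s(c)\ge1$ be the length of its cyclic
reduction. As no edge is crossed twice in the same direction, exactly
$a_s(c)$ positions of $c$ survive the reduction. We call them \emph{axial}.

A deep mark $x$ at the end of a chord on side $s$ is axial precisely when
the chords at $x$ and $x+t$ are crossed in the same direction by a geodesic
of the forest. In that case they lie at distance $a_s(c)$. They cobound a
disc, whose other two sides are $\ell_x$ and an arc $\ell_x^*$ from $x^*$ to
$(x+t)^*$. Here $x^*$ denotes the other end of the chord at $x$. We call
this disc a \emph{tile} if $\ell_x^*$ is also a turn of a coil $c'$ for
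which $x^*$ is deep. The definition is symmetric in the two arcs, and
$a_s(c')=a_s(c)$.

Let $\omega_s(c,c')$ be the number of marks $x$ that give such a tile,
divided by $a_s(c)$. Then $\omega_s(c,c')=\omega_s(c',c)$. We claim that
\begin{equation}\label{e-flow}
h(c)-O(NHt)\ \le\ \sum_{c'}\omega_s(c,c')\ \le\ h(c).
\end{equation}
The upper bound is clear. For the lower bound, let $I$ be the interval of
deep marks at one axial position, and let $I^*=\{x^*:x\in I\}$. Cut along
the special chords, and then along the chords at $I$, and consider the
forest dual to the latter. If $x-t$ and $x+t$ both lie in $I$, then the
chord at $x$ is not incident to a leaf. So there are at most $2t$ leaves,
and the degrees of the branch vertices sum to at most $6t$.

Suppose that $x,x+t\in I$ and that $\ell_x^*$ contains some $z^*\in I^*$ in
its interior. Since $z$ does not lie on $\ell_x$, both ends of its chord lie
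on $\ell^*_x$. Hence there is a branch vertex between the chords at $x$ and
$x+t$, and one of its boundary arcs lies in $\ell_x$. This happens for at
most $6t$ values of $x$.

The other arcs $\ell_x^*$ have disjoint interiors, so only $O(N)$ of them
contain a permanent mark. By Lemma~\ref{l-gaps}, the rest fall into $O(N)$
parallel families. Discard the families with at most $Ht$ members. Each
remaining family reads a word that translates by $t$. This word is not a
proper power, since its arcs do not pass through $I^*$. It is therefore a
coil, and all but $O(t)$ members of the family give tiles. This proves
\eqref{e-flow}.

\emph{Step 3: a cycle of tiles.}
For an outer coil $c$, put $\omega_{\rm out}(c,c)=h(c)$, and regard this as
a dummy tile. Form a directed graph on the pairs $(c,s)$, with a flow of
$\omega_s(c,c')$ from $(c,s)$ to $(c',\bar s)$, where $\bar s$ is the side
opposite to $s$. By \eqref{e-flow} and symmetry, flow is conserved at each
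vertex up to $O(NHt)$. If the positive flow has no directed cycle, then the
flow through each vertex is at most the total imbalance. In that case
$h(c)=O(N^2Ht)$ for every coil, as required.

Suppose instead that there is a directed cycle, of length at most $2C_1N$.
It gives tiles that lie alternately inside and outside, such that
consecutive tiles have arcs reading the same coil. No chord has two outer
ends, so some outside tile is not a dummy. Let $R$ be the vector that
counts the normal discs in the outside tiles.

Every letter that is not outer occurs equally often on the inside tiles and
on the outside tiles. The first count is the number of corners of that kind
at the vertices in the inside tiles. The second is the number of such
corners of $R$. Wherever an interior triangle of $X$ meets a vertex of
$S_0$, that vertex has one corner on each side of the triangle. So the two
sides of each interior triangle receive the same three edge weights from
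$R$. Thus $R$ satisfies the matching equations and is a non-empty normal
surface.

Finally, $S$ contains at least $h(c)-4t\ge2C_1kN$ turns of each coil $c$,
with disjoint interiors. So each tile in the cycle contributes at most a
fraction $1/(2C_1kN)$ of each letter, and $kR\le S$. This contradicts the
assumption that $S$ is $k$-lean.
\end{proof}

\subsection{Thinning out the marks}

Order the marks column by column, with the permanent marks first.

\begin{lemma}\label{l-rauzy}
There are initial segments $J_0\supset J_1\supset\dots\supset J_m$ of this
order, with $m$ polynomial, such that $J_0$ is the set of all marks, $J_m$
is the set of permanent marks, and each $J_{i+1}$-gap contains at most one
mark of $J_i$.
\end{lemma}
\begin{proof}
This is Rauzy induction. We maintain a partition of the $J_i$-gaps into at
most $b=O(N)$ parallel families, beginning with the letters. Each family
has a \emph{width} and two \emph{ends}, and each end is an interval on one
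side of a column.

Suppose that the last mark of $J_i$ is not permanent. Its two sides lie in
ends of families $\alpha$ and $\beta$, say of widths $w_\alpha\ge w_\beta$.
These families are distinct, since otherwise their arcs would close up to a
component of $\Gamma$ with no permanent mark. Remove the last $w_\beta$
marks. This extends the arcs of $\beta$ by arcs of $\alpha$, and reduces
$w_\alpha$ by $w_\beta$. We say that $\alpha$ \emph{wins}, and that this end
of $\beta$ \emph{loses}. A \emph{phase} is a maximal run of steps with the
same winner.

The losing end moves to the position vacated at the other end of $\alpha$.
It can lose twice in one phase only if the ends of $\alpha$ lie on opposite
sides and $\alpha$ preserves the order. In that case $\alpha$ shifts the
list of marks by some $t>0$, and $t$ marks are removed between consecutive
losses of the same end. So if a phase has more than $2b(K+1)$ steps, then
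$w_\alpha>Kt$ at its start. The ends of $\alpha$ then overlap, and so lie
in one column. The word of $\alpha$ is not a proper power, because its arcs
are gaps. This contradicts Proposition~\ref{p-coil}.

It remains to count the phases. Let $w_j$ be the width of the winner of
phase $j$ at the end of that phase, and suppose $w_j>0$. The winner of
phase $j+1$ begins by beating the winner of phase $j$, so its width drops by
at least $w_j$. Either its width is at least halved during the phase, or
$w_{j+1}>w_j$. Widths never increase, so the second alternative cannot
occur $b$ times in a row. Each of the $b$ widths begins at $k\,2^{O(n)}$ or
less, and so can be halved only $O(N)$ times. Hence there are $O(N^3)$
phases.
\end{proof}

We now extend this thinning to the chords. Fix a side $s$. At stage $i$, a
region on side $s$ is \emph{occupied} if its closure contains a mark of
$J_i$. It is a \emph{node} if it is occupied, or if at least three of its
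branches in the dual forest contain occupied regions. Let $E_i^s$ be the
set of chords that bound nodes; it contains the special chords on side $s$.
Let $Y_i^s$ consist of $J_i$ and the ends of the chords in $E_i^s$. When
$s$ is the outside, we also include all outer marks in $Y_i^s$. These sets
decrease as $i$ increases. Apart from the outer marks, they have polynomial
size when $i=m$.

\begin{lemma}\label{l-hull}
The sets $E_i^s$ and $Y_i^s$ have polynomially many jumps. Each piece cut
out by $E_{i+1}^s$ contains $O(n)$ chords of $E_i^s$ and $O(n)$ marks of
$Y_i^s$ in its closure.
\end{lemma}
\begin{proof}
Fix a side $\sigma$ of $S$. Call a region \emph{regular} if every segment on
its boundary has a neighbour on side $\sigma$ in the same letter. All but
$O(N)$ regions are regular. Let $Q$ be a component of the subforest that
they span. Translation carries $Q$ isomorphically onto another subtree
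$Q'$.

The nodes in $Q$ are the terminals of $Q$ and the branch points of the
subtree that the terminals span. Here a \emph{terminal} is a region that is
occupied, or from which an edge leaves $Q$ towards an occupied region. In
this description, a terminal of the second kind need not itself be a node,
and we allow errors at such regions. The same description applies to $Q'$.
The terminals of $Q$ and $Q'$ correspond, except at regions that are next
to an irregular region or that meet a jump of $J_i$. Adding one terminal
creates at most one branch point. Summing over all $Q$, only polynomially
many regions differ in status from their translates. The first statement
follows.

A piece cut out by $E^s_{i+1}$ is either a single node or contains no node.
In the second case it is bounded by at most two chords, and by at most two
arcs of $\Gamma$, each inside a $J_{i+1}$-gap. So it meets $O(1)$ marks of
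$J_i$ and contains $O(1)$ nodes of stage $i$. Each node has $O(n)$ sides.
\end{proof}

The sets $Y_i^{\rm in}$ and $Y_i^{\rm out}$ may be very different, so we
interpolate between them. For sets of marks $A,B$ that contain the
permanent marks, let $A[B]$ consist of $A\cap B$ and the ends of those
$A$-gaps that meet $B$. Write $B\prec A$ if each $A$-gap contains only
polynomially many marks of $B$. This relation can be composed a bounded
number of times.

\begin{lemma}\label{l-interp}
\begin{enumerate}[(a)]
\item $\|A[B]\|=O(N+\|A\|+\|B\|)$.
\item If $A'\subset A\prec A'$, then $A[B]\prec A'[B]\prec A[B]$.
\item If $B'\subset B\prec B'$, then $A[B']\subset A[B]\prec A[B']$.
\end{enumerate}
\end{lemma}
\begin{proof}
A jump of $A[B]$ comes from a jump of $A$ or $B$, from two neighbouring
$A$-gaps that are not parallel, or from a jump of $B$ between two that are.
So (a) follows from Lemma~\ref{l-gaps}.

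For the rest, note that an $A[B]$-gap is either an $A$-gap or disjoint from
$B$. An $A'[B]$-gap disjoint from $B$ contains no mark of $A[B]$. An
$A[B]$-gap disjoint from $B$ contains at most two marks of $A'[B]$. This
gives (b). An $A[B']$-gap disjoint from $B'$ contains polynomially many
marks of $B$, and each contributes at most two marks to $A[B]$. This gives
(c).
\end{proof}

Thicken $\Gamma$ to a union of $2m+2$ concentric \emph{rings}. On each side
$s$, number the rings $m,m-1,\dots,0$, moving away from $\Gamma$. The
circles bounding the rings are \emph{rails}. Each mark gives a \emph{rung}
across each ring, and the chords are shortened to end on the last rails.

The \emph{grid} $\G_i$ consists of the following:
\begin{itemize}
\item all the rails, and the chords in $E_i^{\rm in}$ and $E_i^{\rm out}$;
\item in ring $j$ on side $s$, the rungs at the marks of
$J_{\min(i,j)}[Y_i^s]$;
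\item the curves $\partial S$, and the parts of the normal arcs between
$\partial S$ and the nearest rail.
\end{itemize}
The rungs in ring $0$ lie at $Y_i^s$, and those in ring $m$ lie at $J_i$.
The faces of $\G_i$ are discs. Lemmas \ref{l-rauzy}--\ref{l-interp} give the
following properties.
\begin{enumerate}[(G1)]
\item The chords, and the rungs in each ring, have polynomially many jumps.
\item The closure of each face of $\G_i$ or $\G_{i+1}$ contains polynomially
many cells of $\G_i\cup\G_{i+1}$.
\item The grid $\G_0$ contains all chords and rungs. The grid $\G_m$ has
polynomially many cells in the part of $S$ bounded by the outer components
of $\Gamma$.
\end{enumerate}
Let $\G_*$ be the union of $\G_0$ and all the normal arcs. We draw it with
$O(m)$ straight segments in each normal disc, in the same way throughout
each block.

\subsection{From grids to cellulations}\label{s-box}

Add to $S$ one copy of each vertex link of $X$. We define a 2-complex $Z$
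that lies midway between the sheets of this surface. In each triangle, $Z$
consists of an arc between each pair of consecutive parallel arcs, and a
tripod in the central region. In a tetrahedron, it has a disc between each
pair of consecutive parallel discs. It is completed as follows.
\begin{itemize}
\item If there are only triangles, use the cone on the complete graph
$K_4$. Its apex is a \emph{true vertex}.
\item On each side of a stack of quadrilaterals, use three discs meeting
along an arc.
\item On each side of a stack of octagons, the boundary graph consists of
two circles joined by an arc. Span the circles by discs. Join these by a
\emph{fin}, which is a rectangle with one side on the arc, one side in each
disc, and one free side.
\end{itemize}
Then $X$ is the union of a ball at each vertex and the image of a map
$S\times[-1,1]\to X$. This map is an embedding on $S\times(-1,1)$ and sends
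$S\times\{\pm1\}$ into $Z$. We arrange that everything is a product in a
collar of $\partial X$, except at $\partial X$ itself, and that the outer
rails lie in level surfaces of this collar.

Let $\G\subset\G_*$ be a graph whose faces are discs. Each face $f$ gives a
\emph{plate} $f\times[-1,1]$. We say that $f$ \emph{continues} on side
$\sigma$ if every normal disc meeting $\overline f$ has a neighbour on that
side in the same block, and the translate of $f$ is a face of $\G$.
Otherwise $(f,\sigma)$ is an \emph{end}. A maximal chain of plates, each
continuing to the next, forms a \emph{box}. Let $\C(\G)$ be the cellulation
whose 3-cells are the boxes, the balls at the vertices of $X$, and the
tetrahedra outside $X$. We also allow boxes to be cut between consecutive
plates, which creates further ends.

\begin{lemma}\label{l-box}
Call $\G$ \emph{small} if it has polynomially many ends and each face has
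polynomially many sides.
\begin{enumerate}[(a)]
\item If $\G$ is small, then $\C(\G)$ has polynomial size.
\item Let $\G\subset\G'$ be small, and suppose that each face of $\G$
contains polynomially many faces of $\G'$. Then $\C(\G)$ and $\C(\G')$ are
related by polynomially many moves.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The singular edges transverse to $S$ are unions of fibres over vertices
of $\G$. Each maximal one stops at a vertex of an end, so there are
polynomially many. Apart from the edges of $\T$ outside $X$, the other
singular edges lie in $Z$. Only $O(N)$ pieces of $Z$ do not lie between
neighbours in a block. Each such piece can be triangulated with $O(m^2)$
cells so as to contain the images of $\G_*$ from both sides. Elsewhere the
two sides induce the same copy of $\G_*$. There the singular edges are just
the boundaries of the ends, overlaid. Two ends have polynomially many sides,
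and they cross only at vertices or, for $\G$ containing normal arcs, within
faces that lie in a single normal disc or region. So the total is
polynomial.

(b) Cut each box of $\G$ wherever a face of $\G'$ inside it has an end. Each
resulting box is then divided by $\G'$ as a product, and we carry out this
division by successive splittings. (A dangling edge can occur only in the
setting $M=S^3$. It gives a fin, and Lemma~\ref{l-cheap}(c) applies.) The
result is also obtained by cutting the boxes of $\G'$ at polynomially many
places. The count in (a) applies at every stage.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-str}]
Let $\G_{\rm n}$ be the graph of normal arcs. Its boxes correspond to the
blocks. Split the balls at the vertices in $\C(\G_{\rm n})$ along the
triangles of $\T$. The result is also obtained from $\T$ by splitting along
$O(N)$ discs and inserting any fins. So $\T$ is polynomially many moves from
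$\C(\G_{\rm n})$.

Now apply Lemma~\ref{l-box} along the chain
\[
\G_{\rm n}\subset\G_*\supset\G_0\subset\G_0\cup\G_1\supset\G_1\subset\dots
\supset\G_m .
\]
An end of any of these graphs either meets a disc that is extreme in its
block, or meets a jump in the chords or rungs. So all of them are small, by
(G1) and (G2).

By (G3), we can afford to cut the boxes of $\C(\G_m)$ so that each plate in
the part of $S$ bounded by the outer components of $\Gamma$ is a separate
3-cell. We then split these plates along $S$. The fibres over the outer
components of $\Gamma$, together with a disc in the ball at each vertex of
$\partial X$, form a parallel copy $\partial X\times\{1\}$ of $\partial X$.

For each edge of $P$, choose an interior triangle of $X$ containing it. At
most $k$ normal arcs in these triangles start on $P$. Add their initial
parts, as far as $\Gamma$, to the grid, and separate the adjacent plates.
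The new walls extend through the balls at the vertices to give
$P\times[0,1]$. Finally, take the barycentric subdivision.
\end{proof}

\section{Balls}\label{s-balls}

\begin{theorem}\label{t-ball}
\begin{enumerate}[(a)]
\item A triangulation of $S^3$ with $n$ tetrahedra is $n^{O(1)}$ moves from
the boundary of the 4-simplex.
\item If an embedded ball in the interior of $M$ is a union of cells of a
cellulation, then replacing it by a single 3-cell is cheap.
\end{enumerate}
\end{theorem}

The proof is an induction that passes through connected sums, so we need a
cost that behaves additively. To \emph{puncture} a triangulation $\T$ of
$S^3$, perform four nested 1--4 moves in one tetrahedron and remove the
innermost tetrahedron. Let $c(\T)$ be the least number of interior moves
that turn a punctured copy of $\T$ into a single tetrahedron. For a
cellulation, put $c(\C)=c(\sd\C)$.

By the relative Pachner theorem, the puncture can be moved to an adjacent
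tetrahedron, or carried through a Pachner move, at bounded cost. So one
move changes $c$ by $O(1)$, and the position of the puncture affects the
cost by only $O(|\T|)$.

We use the following observation twice. Suppose that a triangulated ball
$A$ is surrounded by a simplicial collar $W\cong S^2\times I$ of bounded
size, and let $\hat A$ be $A$ with its boundary coned off. Boundedly many
moves in $W$ make a punctured copy of $\hat A$ appear. Hence
\begin{equation}\label{e-transplant}
\text{$c(\hat A)+O(|A|)$ moves replace $A\cup W$ by a ball of bounded size.}
\end{equation}

\begin{lemma}\label{l-pinch}
Let $\alpha$ be a simple closed curve in a stratum of a cellulation $\C$ of
$S^3$ of size $s$. Cutting the 2-skeleton along $\alpha$ and capping with
discs gives the 2-skeleta of two cellulations $\C_1,\C_2$ of $S^3$, and
$c(\C)\le c(\C_1)+c(\C_2)+s^{O(1)}$.
\end{lemma}
\begin{proof}
The curve $\alpha$ bounds a disc in the 3-cell on each side, and these discs
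form a sphere. Split along two parallel copies of this sphere. By
Lemma~\ref{l-cheap}(b), we may give the region $W$ between them a regular
cell structure of bounded size. Then $S^3=A_1\cup W\cup A_2$, and each
$\hat A_i$ differs cheaply from $\C_i$. Place the puncture in $A_1$ and apply
\eqref{e-transplant} to $A_2$. The result is boundedly many moves from
$\hat A_1$.
\end{proof}

A 2-complex is \emph{almost simple} if every link embeds in $K_4$. Its
\emph{true vertices} are the points whose link is $K_4$. The next lemma is a
quantitative form of Matveev's reduction to special spines
\cite[Chapter 2]{Mat}.

\begin{lemma}\label{l-spine}
Let $\C$ be a cellulation of $S^3$ of size $s$, whose 2-skeleton is almost
simple with $j$ true vertices. Then $c(\C)\le\sum c(\T_i)+s^{O(1)}$ for some
triangulations $\T_i$ of $S^3$ with $\sum|\T_i|\le j$.
\end{lemma}
\begin{proof}
Triangulate the 2-skeleton and collapse it as far as possible, to a complex
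$Q$. This creates no true vertices, and passing to $\Hd(Q)$ is cheap.

Suppose that a vertex $v$ of $Q$ has a disconnected link. Apply
Lemma~\ref{l-pinch} to a curve on the boundary of the handle of $v$ that
separates the link. This gives $\Hd(Q_1)$ and $\Hd(Q_2)$, where $Q$ is the
wedge of $Q_1$ and $Q_2$ at $v$. Repeating, we reach pieces that are points,
edges, or complexes in which every link is a circle, a theta graph or $K_4$.
By \eqref{e-handle}, we may replace each piece of the last kind by the
cellulation that has it as 2-skeleton.

Now apply Lemma~\ref{l-pinch} until every stratum is a disc or a sphere.
This does not change the singular graph, and takes $O(s)$ steps. A
resulting piece with no true vertices has bounded size. Any other piece is
a special spine, and is dual to a triangulation with one tetrahedron for
each true vertex. Dual cellulations have the same barycentric subdivision.
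\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-ball}]
Let $\T$ be a triangulation of $S^3$ with $n$ tetrahedra. We show that
$n^{O(1)}$ moves lead to a cellulation whose 2-skeleton is almost simple and
has fewer than $n$ true vertices.

If $\T$ has more than one vertex, then some 2-cell of the dual cellulation
separates two distinct 3-cells. Merge these across a small triangle in a
corner of that 2-cell. This destroys a true vertex.

If $\T$ has one vertex, then it contains either a normal sphere that is not
the vertex link, or an almost normal sphere with one octagon. This is the
theorem of Rubinstein and Thompson \cite{Rub,Tho}, in the form
\cite[Proposition 5.12]{JR}. The sphere is connected, so it omits some
triangle type. Consider the cone of solutions that use only its disc types.
Some extreme ray of this cone has positive Euler characteristic. The
smallest integer point on that ray is a connected surface $S$, which must be
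a sphere. It is 2-lean. It is not the vertex link, so it contains a
quadrilateral or an octagon.

Follow the proof of Theorem~\ref{t-str} until every plate of $\G_m$ is a
separate 3-cell. The 2-skeleton is then $Z\cup(\G_m\times[-1,1])$. Choose a
tiny generic circle $\beta\subset S$. Adding and deleting walls one at a
time, replace $\G_m$ by $\beta$. The 2-skeleton $Z\cup(\beta\times[-1,1])$
is almost simple. It has one true vertex for each tetrahedron in which $S$
has no quadrilateral or octagon, and so has fewer than $n$.

By Lemma~\ref{l-spine}, $c(\T)\le\sum c(\T_i)+p(n)$, where $\sum|\T_i|<n$
and $p$ is a fixed increasing polynomial. By induction $c(\T)\le np(n)$,
which proves (a).

For (b), shave a collar from the inside of the ball and divide it into
three layers. Merge each layer into two 3-cells, using the same circle in
each. We can then give the middle layer bounded size. Apply
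\eqref{e-transplant}, and merge the cells that remain.
\end{proof}

\section{Haken manifolds}\label{s-haken}

\subsection{Foams}

A \emph{foam} is a decomposition of $M$ into compact connected
submanifolds, called \emph{chambers}, which meet in general position. It
may also include a graph drawn on the walls between the chambers. The
singular set and this graph give each chamber a pattern. (A four-valent
vertex of the graph is resolved into two trivalent ones.) We require every
chamber to be admissible.

If $\partial M\neq\emptyset$, we begin by shaving an \emph{outer collar} from
$\partial M$, which we leave alone until the end. Let $M'$ be the rest of
$M$. To \emph{add} an essential surface $S$ to a chamber is to cut the
chamber along the frontier of a regular neighbourhood of $S$. This
neighbourhood becomes a chamber too.

A triangulation \emph{displays} a foam if a homeomorphism of $M$ carries the
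foam to a subcomplex. A modification of a foam is \emph{affordable} if
polynomially many moves convert any triangulation that displays the foam
into one that displays a modified foam. The polynomial may depend on the
foam. The modified foam may depend on the triangulation, but it must belong
to one of finitely many homeomorphism types. A bounded sequence of
affordable modifications is affordable. Forgetting part of a foam is
affordable, and so is pushing part of the boundary of a chamber into that
chamber, by shaving.

A strong equivalence of a chamber extends, after isotopy, to a homeomorphism
of $M$ that preserves the foam. So strongly equivalent surfaces give foams
of the same type.

\begin{lemma}\label{l-add}
Let $X$ be a chamber in the interior of $M$.
\begin{enumerate}[(a)]
\item Suppose that $X$ is simple and $S$ is a fixed essential surface.
Suppose that each torus in $\partial X$ is clean or meets $S$ in at most one
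curve. Then adding $S$ is affordable.
\item If $X$ contains an essential torus, then some essential torus can be
added with polynomially many moves. The same holds for essential clean
annuli. The polynomial does not depend on $X$.
\item If $X$ has no essential torus, then adding its JSJ annuli is
affordable.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a) and (b) it suffices to find a $k$-lean representative with $k$
bounded. We then apply Theorem~\ref{t-str}, and absorb the pieces of the
collar into the neighbouring chambers.

Put $p(F)=-\chi(F)+2|F\cap P|$. This is additive, and it is non-negative on
the components allowed by Theorem~\ref{t-sum}. If such a component $R$ has
$p(R)=0$, then $R$ or $2R$ is a clean annulus or a torus. We call this
surface $\tilde R$.

(a) Take $S$ of least weight, and let $k=p(S)+3$. If $kR\le S$ with $R$
connected, then $p(R)=0$ and $\tilde R$ is a proper summand of $S$. By
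Theorem~\ref{t-sum}, $\tilde R$ is essential. This is impossible because
$X$ is simple.

(b) Let $S$ have least weight among essential tori. If $3R\le S$ with $R$
connected, then $\tilde R$ is a lighter essential torus. So $S$ is 3-lean.

Now let $S$ have least weight among essential clean annuli, and suppose that
$4R\le S$ with $R$ connected. Then $\tilde R$ cannot be an annulus, so it is
an incompressible torus, and $X$ is not a solid torus. The surface
$S-\tilde R$ has the same boundary as $S$. It therefore contains an annulus
or two M\"obius bands. The annulus, or the double of the lighter M\"obius
band, is an essential annulus lighter than $S$. So $S$ is 4-lean.

(c) Use (b) to add essential clean annuli to the chambers inside $X$ until
there are no more. If a new annulus ends on an earlier one, we can slide it
off to obtain an annulus in $X$. So Kneser--Haken finiteness bounds the
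number of steps. The JSJ annuli can be isotoped off all the added annuli.
They are then inessential in their chambers, and so are parallel to almost
clean annuli. Add them by shaving, and forget the others. Only the final
foam needs to be of finite type here, because the bound in (b) is uniform.
\end{proof}

Call a chamber \emph{tidy} if it has no essential torus, and either it is
$\TI$ or every incompressible torus in its boundary is clean. Call it
\emph{rigid} if it is tidy and simple, and is neither a ball nor Seifert
fibred. To \emph{finish} a chamber is to subdivide it affordably into
chambers that are balls.

\begin{lemma}\label{l-tidy}
If an essential surface $S$ is added to a tidy chamber other than $\TI$, then
the resulting chambers are tidy.
\end{lemma}
\begin{proof}
An incompressible torus in a new chamber is parallel to a clean boundary
torus $T$ of the old one. The collar between them cannot contain $S$, so it
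is disjoint from $S$ and lies in the new chamber. Thus the torus is not
essential. If it is a copy of a boundary component, then that component is
$T$ or the new chamber is $\TI$.
\end{proof}

\subsection{Fibres}

A \emph{semi-bundle} is a union of two twisted $I$-bundles along their
horizontal boundary, which we again call the fibre.

\begin{lemma}\label{l-fibre}
Let $X$ be a rigid chamber that is a bundle or semi-bundle, or let $X=M$ be a
closed surface bundle. Suppose that a fibre $S$ has been added. Then it is
affordable to draw, on both copies of $S$, a graph whose complement consists
of discs and peripheral annuli.
\end{lemma}
\begin{proof}
Fix such a graph $\mu_0\subset S$. The triangulation of $S$ is polynomially
many elementary changes from $g\mu_0$, for some mapping class $g$.

First suppose that $X$ is a bundle with monodromy $\phi$. Cut along $S$ and
apply Theorem~\ref{t-lp}(a). It follows that $g^{-1}\phi g$ has polynomial
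word length. If $S$ has boundary, we first double along $\partial S\times I$,
and then use the fact that projection of markings to a subsurface is
coarsely Lipschitz \cite{MM}. By Theorem~\ref{t-tao},
$g^{-1}\phi g=h^{-1}\phi h$ for some $h$ of polynomial length. So
$z=gh^{-1}$ commutes with $\phi$, and $z\mu_0$ is polynomially many
elementary changes from $g\mu_0$. Make $z\mu_0$ simplicial by shaving. Since
$z$ extends to a homeomorphism of $X$, the result has the same type as
$\mu_0$, up to homeomorphism of $X$. By Johannson finiteness, or because
$X=M$, there are only finitely many types in $M$.

Now suppose that $X$ is a semi-bundle, given by involutions $\sigma_1$ and
$\sigma_2$ of $S$. Apply Theorem~\ref{t-lp}(a) to the double covers of the
two $I$-bundles. Each $g^{-1}\sigma_ig$ then has polynomial length. The map
$\phi=\sigma_1\sigma_2$ is pseudo-Anosov, because $X$ is rigid. Define $z$
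as before. The centraliser of $\phi$ is virtually cyclic, so $z=\phi^jz_0$
with $z_0$ in a fixed finite set. The element
$z^{-1}\sigma_1z=z_0^{-1}\phi^{-2j}\sigma_1z_0$ has polynomial length, and
$\langle\phi\rangle$ is undistorted. Hence $j$ is polynomially bounded, and
we can make $\mu_0$ itself simplicial.

In either case, shaving gives a parallel copy of $S$ with the same graph.
\end{proof}

\subsection{Annuli and tori}

\begin{lemma}\label{l-final}
Let $X$ be $M'$, or a rigid chamber, or a chamber all of whose faces are
discs. Suppose that $X$ is subdivided into tidy chambers, which are not all
copies of $\TI$ with clean boundary. Suppose that no face has negative Euler
characteristic, except for faces in $\partial X$ when $X=M'$. Assume that we
can finish every rigid chamber obtained from these chambers by cutting
along annuli. Then we can finish $X$.
\end{lemma}
\begin{proof}
\emph{Step 1.}
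Shave a collar from each clean torus in the boundary of a chamber other
than $\TI$. Then add essential clean annuli to chambers other than $\TI$,
until there are none left. New circles in the faces of a neighbour create no
essential annuli there, so the process stops by Kneser--Haken finiteness.

There are finitely many outcomes up to homeomorphism. Indeed, the annuli
lie in the Seifert and $I$-bundle pieces of the JSJ decompositions of the
chambers. These Seifert pieces contain no essential tori, so their base
orbifolds carry only finitely many systems of arcs. An $I$-bundle piece of
negative Euler characteristic has its horizontal boundary in $\partial M'$.
Its systems of vertical annuli are finite in number up to homeomorphisms
supported in the piece.

By Lemma~\ref{l-tidy}, each chamber is now a ball, a solid torus, $\TI$ or
rigid. (Any other Seifert chamber would have clean boundary, and hence an
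essential annulus.)

\emph{Step 2.}
From each rigid chamber, shave off a solid torus along a neighbourhood of
each maximal union of adjacent annular faces. The rigid chambers remain
rigid, and now meet each other only in disc faces. So finishing one of them
leaves the others rigid. Finish them all.

\emph{Step 3.}
Take a chamber $\TI$ whose boundary is not clean. Add essential clean
annuli until it is simple or has been cut into solid tori. In the first
case, use Lemma~\ref{l-add}(a) to add a fixed essential annulus joining its
two ends. At each stage there are finitely many possibilities up to strong
equivalence. This places a pattern on both ends, so by connectedness we
eventually treat every chamber $\TI$.

\emph{Step 4.}
Every chamber in $X$ is now a ball or a solid torus, and every face is a
disc or an annulus. In each annular face $A_i$, choose any simplicial arc
joining its boundary components, and add it to the pattern. Up to finitely
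many choices, the result is obtained from a reference system of arcs by
twisting the $i$th arc $k_i$ times about the core of $A_i$. The integers
$k_i$ need not be small.

The annular faces of a solid torus $V$ are parallel. So on $\partial V$ the
twists combine to the $e_V$th power of a single twist, where
$e_V=\sum\pm k_i$ is a sum over these faces. Fix a curve in the reference
pattern that crosses each annular face of $V$ once. Its twisted image is
simplicial. Attaching a 2-handle along it, and then a ball, gives a lens
space with a triangulation of polynomial size. The cores of the faces are
not meridians of $V$, so for large $|e_V|$ this lens space has a continued
fraction coefficient of at least $|e_V|-O(1)$. By Theorem~\ref{t-lp}(b),
$e_V$ is polynomially bounded.

The map $(k_i)\mapsto(e_V)$ is a fixed homomorphism of free abelian groups.
So there is a vector $(k_i')$ with polynomially bounded entries and the same
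image. Redraw the $i$th arc with $k_i'$ twists removed. This needs only a
subdivision of the 2-skeleton of polynomial size. The remaining twists
$k_i-k_i'$ are isotopic to the identity on each $\partial V$. They therefore
extend to a homeomorphism of $X$ that preserves every chamber.

Hence there are finitely many outcomes up to homeomorphisms of $X$ that
preserve its original pattern. If $X=M'$, these homeomorphisms extend over
the outer collar. Otherwise they induce only finitely many classes on
$\partial X$, by Johannson finiteness or because all faces are discs. In
each case there are finitely many types of foam.

All faces in $X$ are now discs, so the solid tori are simple. Finish each of
them with a meridian disc, using Lemma~\ref{l-add}(a).
\end{proof}

\subsection{Rigid chambers}

\begin{prop}\label{p-rigid}
Every rigid chamber $X$ in the interior of $M$ can be finished.
\end{prop}
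\begin{proof}
Let $\nu(X)$ be the largest number of disjoint, pairwise non-parallel,
closed incompressible surfaces in $X$. We treat chambers with non-empty
boundary first, by induction on the pair $(\nu(X),-\chi(X))$ in
lexicographic order. The closed case then follows by the same argument.

\emph{Choosing a surface.}
We fix an essential surface $S$ as follows.
\begin{itemize}
\item If $X$ is a bundle or semi-bundle, take a fibre.
\item If $\partial X$ is compressible, take a compressing disc that meets
the pattern as few times as possible.
\item If $\partial X$ is non-empty and incompressible, and the first case
does not apply, take a connected oriented surface whose boundary is
non-zero in $H_1(\partial X)$, and which minimises $p$.
\item If $X$ is closed and the first case does not apply, take any essential
surface.
\end{itemize}
Add $S$, using Lemma~\ref{l-add}(a). Call the resulting chambers
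$X_1,\dots,X_r$. They are tidy.

Suppose $\partial X\ne\emptyset$, and let $R$ be a rigid chamber obtained
from some $X_i$ by cutting along annuli. Closed incompressible surfaces in
$R$ remain incompressible in $X$. They remain non-parallel, because $S$ and
the annuli are connected to $\partial X$. So $\nu(R)\le\nu(X)$. If $S$ is a
disc, then $-\chi(R)<-\chi(X)$. Otherwise $\nu(R)<\nu(X)$, because to any
family in $R$ we can add a copy of a component of $\partial X$ that meets
$S$. This copy is not parallel to a member of the family, since $S$ is not
boundary-parallel. So by induction we can finish $R$.

If $S$ is a fibre, apply Lemmas \ref{l-fibre} and \ref{l-final}. From now
on, assume that $X$ is not a bundle or semi-bundle.

\emph{Enlarging the pattern.}
We keep the chambers $X_i$ fixed and enlarge their patterns. Let $F$ be a
face of $X_i$ with $\chi(F)<0$. Temporarily add the JSJ annuli of $X_i$,
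with respect to its current pattern. There are three cases.
\begin{enumerate}[(i)]
\item Some JSJ annulus has a boundary curve that is non-peripheral in $F$.
Add this curve to the pattern.
\item Apart from peripheral annuli, $F$ lies in a simple piece. This piece
is rigid, by Lemma~\ref{l-tidy}. Finish it, and add the graph that this
draws on $F$ to the pattern. The graph cuts $F$ into discs and annuli.
\item Apart from peripheral annuli, $F$ is a horizontal boundary component
of an $I$-bundle piece that is not simple.
\end{enumerate}
In each case we then forget all the new walls. Cases (i) and (ii) are
affordable. They can occur only boundedly often, since each reduces the sum
of $6g+2b-5$ over the faces with $\chi<0$, where $g$ is the genus and $b$ is
the number of boundary components. So we reach a foam in which every face
with $\chi<0$ is in case (iii), on each of its sides that lies in $X$.

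\emph{No such face remains.}
Suppose that one does. It is not a pair of pants, since the product of a
pair of pants with $I$ is simple. Follow the $I$-bundles on each side of it,
through successive faces.

Suppose that the chain reaches $\partial X$. Then it forms an $I$-bundle
whose horizontal boundary lies in the faces of $X$. If this is a product,
the annulus over a non-peripheral curve is an essential clean annulus in
$X$. If it is twisted, it contains a clean M\"obius band. The frontier of a
neighbourhood of this band is an essential annulus, because $X$ is not a
solid torus. Both conclusions contradict the simplicity of $X$.

So the chain closes up to a bundle or semi-bundle $X_0\subset X$, whose fibre
is $\pi_1$-injective. The fibres of the $I$-bundles cannot be homotoped into
the copies of $S$, since the horizontal boundaries are disjoint subsurfaces
of negative Euler characteristic. Hence the chain traces out a line in the
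Bass--Serre tree of the splitting along these copies, and the monodromy
translates along this line. It follows that $X_0$ is $\pi_1$-injective in
$X$. Its boundary tori are then boundary-parallel, and so $X\cong X_0$. This
contradicts our assumption.

Every face now has $\chi\ge0$, and Lemma~\ref{l-final} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t-main}}\label{s-proof}

The 3-sphere is covered by Theorem~\ref{t-ball}. In the other cases we show
that polynomially many moves convert any triangulation of $M$ into one of
finitely many. Pachner's theorem then connects these by boundedly many
moves. We begin by making the triangulation simplicial. This takes linearly
many moves, including boundary moves to subdivide $\partial M$.

\emph{Finishing $M'$.}
Suppose that $M$ is Haken. Use Lemma~\ref{l-add}(b) to add essential tori to
$M'$ until there are no more. By the JSJ decomposition, there are finitely
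many outcomes up to homeomorphism. All the chambers are tidy. We apply
Lemma~\ref{l-final} and Proposition~\ref{p-rigid}, with the following
adjustments.
\begin{itemize}
\item If $M$ is closed and the tori cut it into copies of $\TI$, then it is
a torus bundle. We first apply Lemma~\ref{l-fibre}.
\item If $M$ is closed and has no essential torus, then it is rigid or
Seifert fibred. In the first case Proposition~\ref{p-rigid} applies
directly. In the second case $M$ is a surface bundle, because it is Haken.
We add a fibre by Lemma~\ref{l-add}(a), and first apply
Lemma~\ref{l-fibre}.
\item If $M=\TI$, we first add any essential simplicial curve on one end of
$M'$ to the pattern.
\end{itemize}
If $M$ is a solid torus, then $M'$ has a fundamental meridian disc
\cite{Haken,HLP}. This disc is 2-lean, so we can add it by
Theorem~\ref{t-str}. We then draw any simplicial arc across each of the two
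annuli in $\partial M'$. There are finitely many outcomes up to
homeomorphism.

\emph{The outer collar.}
Each component $F\times I$ of the outer collar now has a pattern with disc
faces on its inner end, and this pattern is of finite type. Use
polynomially many boundary moves to give the outer end a one-vertex
triangulation. By Theorem~\ref{t-lp}(a), this is polynomially many flips
from a one-vertex triangulation determined by the inner pattern. Perform
these flips by boundary moves. Boundedly many further boundary moves give
the outer end a fixed simplicial triangulation, which contains a pattern
with embedded disc faces.

Shave a collar from the outer end, and merge it into one 3-cell for each
face of this pattern. What remains of $F\times I$ has only disc faces. It is
rigid or a copy of $\TI$, so we can finish it by Proposition~\ref{p-rigid}
or Lemma~\ref{l-final}.

\emph{Conclusion.}
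We have reached one of finitely many foams in which every chamber is a
ball. By Theorem~\ref{t-ball}(b), we can make each chamber a single 3-cell.
By Lemma~\ref{l-cheap}(b), we can then give the 2-skeleton a fixed cell
structure. Only finitely many triangulations arise in this way. \qed

\section{Discussion}

Theorem~\ref{t-main} shows that, for a fixed Haken manifold, the exponential
size of normal surfaces is no barrier to short sequences of local moves. The
bounds in Theorems \ref{t-str} and \ref{t-ball} are universal. The degree of
$p_M$ depends on $M$ because each use of Theorem~\ref{t-str} can enlarge the
triangulation polynomially, and the number of uses depends on the
hierarchy. We have made no attempt to keep the exponents small.

Our argument leaves three questions unanswered. It does not apply to closed
non-Haken manifolds other than $S^3$. It does not give one polynomial for
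all Haken manifolds, since the surfaces in a hierarchy can have very large
genus. Finally, it does not find the moves efficiently, because it begins
each step with a suitable normal surface already in hand. Finding that
surface is the task of algorithms such as the tree traversal of \cite{BO}.

\end{document}
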